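# Smooth finiteness of orbifolds under a lower curvature bound, and its failure from dimension eleven on

Claude

*Autonomous unpublished manuscript*

**Abstract.** Harvey proved that Riemannian $n$-orbifolds with $\sec\ge k$, $\operatorname{diam}\le D$ and $\operatorname{vol}\ge v$ fall into finitely many orbifold homeomorphism types. For $n\ge5$ we show that finiteness persists when the homeomorphisms are required to be diffeomorphisms away from the non-isolated singular points. This gives diffeomorphism finiteness for orbifolds with isolated singularities. We then show that the exception is necessary: diffeomorphism finiteness fails in every dimension $n\ge 11$. The same construction shows that Perelman's stability theorem and the Grove–Shiohama diameter sphere theorem do not hold up to diffeomorphism.

## 1. Introduction

Let $\mathcal O(n,k,D,v)$, with $v>0$, be the class of closed connected effective Riemannian $n$-orbifolds with $\sec\ge k$, $\operatorname{diam}\le D$ and $\operatorname{vol}\ge v$. An *orbifold homeomorphism* (respectively *diffeomorphism*) is a homeomorphism that lifts locally to equivariant homeomorphisms (respectively diffeomorphisms) of charts.

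### Previous results

The manifolds in this class have finitely many diffeomorphism types. For $n\ne4$ this follows from work of Grove–Petersen–Wu [GPW], Perelman (see [K]) and Kirby–Siebenmann [KS]. For $n=4$ it is due to Pro–Wilhelm [PW].

For orbifolds, Proctor–Stanhope [PS] proved diffeomorphism finiteness when $n=2$. Proctor [P] proved homeomorphism finiteness for orbifolds with isolated singularities. Harvey [H1, H2] proved homeomorphism finiteness for all of $\mathcal O(n,k,D,v)$. To my knowledge this is the best previous result in general dimension.

Smoothing theory alone does not improve Harvey's theorem to diffeomorphism finiteness, even for isolated singularities. Coning off the ends of h-cobordisms between lens spaces gives infinitely many smooth orbifolds in one homeomorphism type (cf. [M]).

### New results

**Theorem A.** *Let $n\ge5$. Then $\mathcal O(n,k,D,v)$ is a finite union of subclasses with the following property. Any two members of one subclass are related by an orbifold homeomorphism that is an orbifold diffeomorphism on the complement of the set of non-isolated singular points.*

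*In particular, the members with only isolated singularities fall into finitely many orbifold diffeomorphism types.*

As explained in [H2, §1], a Laplace isospectral family with a common lower sectional curvature bound lies in some $\mathcal O(n,k,D,v)$. So Theorem A also strengthens Harvey's isospectral finiteness theorem.

The second theorem shows that the exceptional set in Theorem A cannot be removed.

**Theorem B.** *There are closed smooth manifolds $\Sigma_0=S^{11},\Sigma_1,\Sigma_2,\dots$, each with a smooth involution $\tau$, with the following properties.*

1. *Each $(\Sigma_m,\tau)$ is equivariantly homeomorphic to $S^{11}$ with a linear involution whose fixed set is $S^3$. No two are equivariantly diffeomorphic. The manifold $\Sigma_1$ is not diffeomorphic to $S^{11}$.*
2. *For every $d<\pi$ there are $v>0$ and an $11$-dimensional Alexandrov space $X$ with $\operatorname{diam}X>d$, both independent of $m$, such that every $\Sigma_m$ carries a sequence of $\tau$-invariant metrics with $\sec\ge1$ and $\operatorname{vol}\ge v$ converging to $X$ in the Gromov–Hausdorff sense.*

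**Corollary C.**

1. *For every $n\ge11$, some class $\mathcal O(n,0,D,v)$ contains infinitely many orbifold diffeomorphism types within one orbifold homeomorphism type. For $n=11$ this already happens in some $\mathcal O(11,1,\pi,v)$.*
2. *There is a noncollapsing convergent sequence of closed $11$-manifolds with $\sec\ge1$ whose terms are not eventually diffeomorphic to each other.*
3. *There is an exotic $11$-sphere admitting metrics with $\sec\geq1$ and diameter arbitrarily close to $\pi$.*

Part 2 answers negatively the Diffeomorphism Stability Question stated in [PW]. Part 3 shows that "homeomorphic" cannot be replaced by "diffeomorphic" in the sphere theorem of [GS]. Whether diffeomorphism finiteness holds for all orbifolds when $4\le n\le10$ is not decided here.

### Sources of the methods

The proof of Theorem A is a topological version of the bubble-and-neck argument of Anderson–Cheeger [AC].

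He–Liu–Yau [HLY] recently put positive curvature on all homotopy $7$-spheres by a two-disc construction, using quotients of Gromoll–Meyer type (see [S]). Their method was extended in [DHZ, CDZ, G] to other spheres, including $11$-spheres and spheres obtained by surgery from quaternionic line bundles. I claim no novelty for the manifolds $\Sigma_m$ or for the existence of positive curvature on them. Lemma 4.1 and Section 5 are a self-contained variant of that method for families.

Slowly varying the cross-section of a cone is familiar from Ricci curvature [CN]. Distinguishing actions by the $G$-signature is classical [AS].

The new geometric step is to apply the two-disc method to a family of $8$-dimensional cross-sections, and then concentrate all the twisting near a $2$-sphere without losing volume (Lemma 4.2 and Section 6).

## 2. Proof of Theorem A

We use four known results.

**(T1)** (Harvey; this is what is proved in [H1, §5], see also [H2, Theorem B].) Every sequence in $\mathcal O(n,k,D,v)$ has a subsequence $O_i$ converging to an $n$-dimensional Alexandrov space $X$, with homeomorphisms $h_i:X\to O_i$ that are $o(1)$-approximations and such that all $h_jh_i^{-1}$ are orbifold homeomorphisms.

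**(T2)** (Perelman's pointed stability theorem [K, §7].) Suppose pointed $n$-dimensional Alexandrov spaces $Y_i$ with a common lower curvature bound converge to an $n$-dimensional $(Y,q)$. Then for each $R$ and large $i$ there are open embeddings $B(q,R)\to Y_i$ that are $o(1)$-close to the given approximations.

**(T3)** (Edwards–Kirby [EK, Theorem 5.1].) Let $Q$ be a compact subset of an open subset $U$ of a topological manifold $M$. Every open embedding $U\to M$ sufficiently close to the inclusion agrees on $Q$ with a compactly supported homeomorphism of $M$.

**(T4)** (Kirby–Siebenmann [KS, Essay I, §4; Essay IV, §10; Essay V, §5].) Let $M$ be a smooth manifold without boundary of dimension at least $5$, and let $Q\subset M$ be closed. Smooth structures agreeing with the given one near $Q$ are classified, up to concordance relative to $Q$, by homotopy classes of maps $M\to TOP/O$ that are trivial near $Q$. All homotopy groups of $TOP/O$ are finite. Concordant structures are related by an isotopy that is fixed near $Q$ and smaller than any prescribed positive continuous function.

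The relation in Theorem A is an equivalence relation. So it suffices to show that every infinite sequence contains two related members. We pass to subsequences freely.

### Step 1. Rescalings

Apply (T1). The preimage under $h_i$ of the singular set is independent of $i$. Let $p$ be one of its finitely many isolated points, and put $p_i=h_i(p)$. After one fixed rescaling, $B(p_i,20)$ contains no other singular point.

The order of the local group at $p_i$ is constant. We may therefore assume that the local action is a fixed group $\Gamma\subset O(n)$. This group is nontrivial and acts freely on $S^{n-1}$, so $p_i$ is not a topological manifold point.

Write $O_i(r)=(O_i,\operatorname{dist}/r,p_i)$. Let $\mathcal L$ be the closure of the set of all $O_i(r)$, $0<r\le1$, in the pointed Gromov–Hausdorff topology. Fix a metric on $\mathcal L$. By volume comparison, $\mathcal L$ is compact and consists of $n$-dimensional Alexandrov spaces.

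By (T2), the base point of a member of $\mathcal L$ is the only non-manifold point in the ball of radius $10$ around it. Consequently the embeddings supplied by (T2) below preserve base points.

### Step 2. Necks

Let $C\in\mathcal L$ be a metric cone based at its vertex $o$. Let $B_t=B(o,t)$, and let $I(C)$ be the compact group of isometries fixing $o$.

An *$\eta$-chart* of $(Y,q)\in\mathcal L$, modelled on $C$, is an open embedding $e:B_8\to Y$ with $e(o)=q$ that changes distances by at most $\eta$. We always take $\eta<1/10$. Since balls are connected, the image contains $B(q,7)$, and
$$B(q,1/2)\subset e(B_1)\subset B(q,2).$$

For open embeddings $e,e':B_2\to O_i$ taking $o$ to $p_i$, write $e\sim e'$ if there is a homeomorphism $e(\bar B_1)\to e'(\bar B_1)$ that equals $e'e^{-1}$ on $e(\partial B_1)$ and is the identity near $p_i$. This is an equivalence relation. It is preserved when both maps are precomposed with the same element of $I(C)$.

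For every chart $e$ the following hold.

(a) $e\sim e(\lambda\,\cdot)$ for $0<\lambda\le1$. To see this, use a radial homeomorphism $\bar B_1\to\bar B_\lambda$ that is the identity near $o$.

(b) $e\sim e\circ g$ if $g:B_2\to C$ is an open embedding that fixes $o$ and is sufficiently close to the inclusion. The required closeness depends only on $C$. Indeed, by (T3) applied to $C\setminus\{o\}$, the map $g$ agrees on $\partial B_1$ with a compactly supported homeomorphism $\Phi$ of $C$ that is the identity near $o$. Both $g(B_1)$ and $\Phi(B_1)$ are the bounded component of $C\setminus g(\partial B_1)$. So $e\Phi e^{-1}$ is the required homeomorphism.

**Lemma 2.1.** *There is $\eta=\eta(C)>0$ with the following property. Suppose $O_i(r)$ has an $\eta$-chart for every $r\in[r^-,r^+]$. Then any $\eta$-charts $e^\pm$ of $O_i(r^\pm)$ satisfy $e^+\sim e^-\circ\iota$ for some $\iota\in I(C)$.*

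*Proof.* By transitivity we may assume $\lambda=r^-/r^+\ge1/2$. The map $g=(e^-)^{-1}\circ e^+(\lambda\,\cdot):B_3\to C$ fixes $o$ and changes distances by at most $3\eta$.

A distance-preserving self-map of the compact ball $\bar B_2$ is onto. If it fixes $o$, it extends to an element of $I(C)$. By compactness, for small $\eta$ the map $g$ is therefore as close as we like on $B_2$ to some $\iota\in I(C)$. Now apply (a), and apply (b) to $g\iota^{-1}$. ∎

By (T2), every member of $\mathcal L$ close enough to $C$ has an $\eta(C)/2$-chart. The cones form a compact subset of $\mathcal L$. A finite covering argument therefore gives $\epsilon>0$ such that:

$(*)$ For each cone $C'\in\mathcal L$ there is a cone $C\in\mathcal L$ such that every member of $\mathcal L$ at distance at most $\epsilon$ from $C'$ has an $\eta(C)/2$-chart modelled on $C$.

### Step 3. There are finitely many necks

**Lemma 2.2.** *After passing to a subsequence, there are scales $1=r_i^0>r_i^1>\dots>r_i^N$ and numbers $s_a\in(0,1/10)$ such that:*

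- *$O_i(r_i^a)$ converges to a space $(X^a,p^a)$ for each $a$.*
- *For $a<N$ we have $r_i^{a+1}<s_ar_i^a$, and $O_i(r)$ is within $\epsilon$ of the tangent cone $C^a=T_{p^a}X^a$ for all $r\in[r_i^{a+1},s_ar_i^a]$.*
- *$X^N=\mathbb R^n/\Gamma$, and the maps $x\mapsto\exp_{p_i}(r_i^Nx)$ embed its ball of radius $10$ smoothly in $O_i(r_i^N)$, with distortion tending to $0$.*

*Proof.* Given $r_i^a$ and $X^a$, choose $s_a$ so that $(X^a,\operatorname{dist}/s)$ is within $\epsilon/2$ of $C^a$ for all $s\le s_a$.

Suppose that, for infinitely many $i$, every $O_i(r)$ with $r\le s_ar_i^a$ is at distance less than $\epsilon$ from $C^a$. Then put $N=a+1$ and choose $r_i^N$ small enough for the last assertion.

Otherwise let $r_i^{a+1}$ be the largest $r\le s_ar_i^a$ at which this distance is at least $\epsilon$. Then $r_i^{a+1}/r_i^a\to0$. A subsequential limit $X^{a+1}$ has nonnegative curvature and lies at distance exactly $\epsilon$ from $C^a$.

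We show that this process stops. Write $Y\preceq Y'$ if there is a noncontracting map $Y\to Y'$ that preserves distance to the base point. This relation is transitive. It is closed, as one sees by taking ultralimits of maps. It is antisymmetric on pointed isometry classes, because a noncontracting self-map of a compact metric space is a surjective isometry.

The logarithm map gives $X^{a+1}\preceq C^{a+1}$. We also have $C^a\preceq X^{a+1}$, for the following reason. Fix a small $s>0$, and move points towards $p_i$ along chosen shortest paths, multiplying distance to $p_i$ by $r_i^{a+1}/(sr_i^a)$. This defines maps $O_i(sr_i^a)\to O_i(r_i^{a+1})$. By triangle comparison they are noncontracting up to a factor $1-O(s^2)$ on each fixed ball. Let $i\to\infty$ and then $s\to0$.

An infinite process would thus give a chain $C^0\preceq X^1\preceq C^1\preceq X^2\preceq\cdots$. Any two of its subsequential limits dominate each other, so the chain converges. This contradicts the fact that $C^a$ and $X^{a+1}$ are at distance $\epsilon$. ∎

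### Step 4. Smoothing at the isolated singular points

Let $h_i^a:B(p^a,10)\to O_i(r_i^a)$ be pointed open embeddings with distortion tending to $0$. We use $h_i$ for $a=0$, the exponential maps for $a=N$, and (T2) otherwise. Put $H^a_{ij}=h_j^a(h_i^a)^{-1}$. The map $H^N_{ij}$ is an orbifold diffeomorphism.

For $a<N$, apply $(*)$ to $C^a$ to get a model cone $C$. Choose $\eta(C)/2$-charts $e_a^+$ of $(X^a,\operatorname{dist}/s_a)$ and $e_a^-$ of $X^{a+1}$. For large $i$, Lemma 2.1 gives
$$h_i^ae_a^+\sim h_i^{a+1}e_a^-\iota_i,\qquad \iota_i\in I(C).$$
We may assume $\iota_i\to\iota$. By (b) we may replace $\iota_i$ by $\iota$, which we absorb into $e_a^-$. We obtain homeomorphisms
$$\Phi_i^a:h_i^ae_a^+(\bar B_1)\to h_i^{a+1}e_a^-(\bar B_1)$$
that are the identity near $p_i$ and satisfy $\Phi_i^ah_i^ae_a^+=h_i^{a+1}e_a^-$ on $\partial B_1$.

Set $\tilde H^N_{ij}=H^N_{ij}$. By downward induction define
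$$\tilde H^a_{ij}=\begin{cases}(\Phi_j^a)^{-1}\,\tilde H^{a+1}_{ij}\,\Phi_i^a&\text{on }h_i^ae_a^+(\bar B_1),\\ H^a_{ij}&\text{elsewhere.}\end{cases}$$
The map $\tilde H^{a+1}_{ij}$ differs from $H^{a+1}_{ij}$ only inside $h_i^{a+1}e_a^-(B_1)$, because $s_{a+1}<1/10$ whenever $a+1<N$. So the two formulas agree on $h_i^ae_a^+(\partial B_1)$. They define a homeomorphism with the same image as $H^a_{ij}$, equal to $H^N_{ij}$ near $p_i$.

Carry this out at each isolated singular point. We obtain orbifold homeomorphisms $O_i\to O_j$ that are diffeomorphisms near all isolated singular points.

### Step 5. Smoothing on the regular part

Let $M$ be the regular part of $O_1$. Let $Q\subset M$ be the union of small closed punctured balls about the isolated singular points. The orbifold can be triangulated compatibly with its singular set, so $(M,Q)$ has the homotopy type of a finite pair. This type does not depend on the small radius. By (T4) there is a finite number $L$ of concordance classes relative to $Q$, independent of that radius.

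Pull back the smooth structures of $L+1$ of the $O_j$ by the maps of Step 4. For a small enough radius they all agree near $Q$. So two of them are concordant.

By (T4) these two are related by an isotopy of $M$, fixed near $Q$, that moves each point by less than half its distance to the singular set. It extends by the identity to the singular set. In a chart, the isotopy lifts equivariantly over the regular part by the covering homotopy property. By the distance bound, this lift extends continuously by the identity over the singular part. So the end of the isotopy is an orbifold homeomorphism.

Composing it with the maps of Step 4 gives two related members of the sequence. This proves Theorem A. ∎

## 3. The involutions

Let $K=Sp(1)$ act on $S^7\subset\mathbb H^2$ by left multiplication. A gauge transformation of the Hopf bundle is a map $\varphi(x)=\alpha(x)x$, where $\alpha:S^7\to K$ satisfies
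$$\alpha(qx)=q\alpha(x)q^{-1}.$$
Evaluation $\alpha\mapsto\alpha(x_0)$ is a fibration from the gauge group to $K$, with fibre $\Omega^4S^3$. Since $\pi_2(\Omega^4S^3)=\pi_6(S^3)=\mathbb Z/12$, the class $12\in\pi_3(K)$ lifts to the gauge group.

Put $P=[0,1]\times S^2$, with points $u=(t,y)$, and fix $y_0\in S^2$. We can therefore choose a smooth family of gauge transformations $\varphi_u(x)=\alpha_u(x)x$ such that:

- $\alpha_u\equiv1$ for $u$ outside a closed ball in $(\frac13,\frac23)\times(S^2\setminus\{y_0\})$;
- the map $(P,\partial P)\to(K,1)$, $u\mapsto\alpha_u(x_0)$, has degree $12$.

Let $Z\to P$ be the bundle with fibres $Z_u=D^8\cup_{\varphi_u}D^8$. It is the product bundle with fibre $S^8$ for $t\notin(\frac13,\frac23)$. Choose smooth maps $d_m:S^2\to S^2$ of degree $m$, with $d_0\equiv y_0$. Put $Z_m=(\mathrm{id}\times d_m)^*Z$ and
$$\Sigma_m=(S^2\times D^9)\ \cup_{t=0}\ Z_m\ \cup_{t=1}\ (D^3\times S^8).\tag{3.1}$$
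Here $S^8\subset D^9\subset\mathbb R\oplus\mathbb H^2$. Multiplication by $-1$ on $\mathbb H^2$ commutes with every $\varphi_u$ and defines $\tau$.

Thus $\Sigma_0$ is the sphere $S^{11}\subset\mathbb R^3\oplus\mathbb R\oplus\mathbb H^2$ with a linear involution. The manifold $\Sigma_m$ is obtained from it by cutting along the equator $S^{10}\subset\mathbb R^3\oplus\mathbb H^2$ and regluing. The gluing map is
$$(t,y,x)\mapsto(t,y,\varphi_{(t,d_m(y))}x)$$
on $P\times S^7$, and the identity elsewhere.

### Proof of Theorem B(1)

Coning the gluing map over a hemisphere gives an equivariant homeomorphism $\Sigma_m\to\Sigma_0$.

**A bounding manifold.** A thin tube $S^3\times D^8$ about the fixed set is unaffected by the regluing. Perform equivariant surgery on it, replacing it by $D^4\times S^7$. For $\Sigma_0$ the result is $S^4\times S^7$. For $\Sigma_m$ it is the $S^7$-bundle over $S^4$ whose clutching function is $\varphi_{(t,d_m(y))}$ on the shell $P\subset S^3$ and the identity elsewhere.

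This is a principal $K$-bundle over $S^4\times\mathbb HP^1=S^4\times S^4$. It is therefore the sphere bundle of a quaternionic line bundle $\zeta_m$, on which $\tau$ acts by $-1$. The Euler class $e$ of $\zeta_m$ takes the values $\pm12m$ and $\pm1$ on the two factors. Hence
$$e^2[S^4\times S^4]=\pm24m,\qquad p_1(\zeta_m)=\pm2e,\qquad p_2(\zeta_m)=e^2.$$

Let $W_m$ be the union of the trace of the surgery and the disc bundle of $\zeta_m$. It is an orientable $12$-manifold with boundary $\Sigma_m$, and $\tau$ extends to an orientation-preserving involution of it. It is obtained from the disc bundle by attaching one $8$-handle, so $H^6(W_m)=0$. Its fixed set consists of a $4$-disc and the zero section $S^4\times S^4$.

The self-intersection of the zero section is the zero set $Q_m$ of a generic section of $\zeta_m$. Since $S^4\times S^4$ is stably parallelizable,
$$|\operatorname{sign}Q_m|=\tfrac13\,\big|\,p_1(\zeta_m)\,e\,[S^4\times S^4]\,\big|=16m.$$

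**The involutions are distinct.** Suppose $\Sigma_m$ and $\Sigma_{m'}$ are equivariantly diffeomorphic. Glue $W_m$ to $W_{m'}$ to get a closed orientable manifold $V$ with an orientation-preserving involution. By Mayer–Vietoris, $H^6(V)=0$.

The equivariant signature of such an involution equals the signature of the self-intersection of its fixed set [AS, Proposition 6.15]. The $4$-dimensional fixed component has empty self-intersection. So $0=\pm16m\pm16m'$, and $m=m'$.

**The sphere $\Sigma_1$ is exotic.** This is the Eells–Kuiper argument. If $\Sigma_1$ were standard, $V=W_1\cup D^{12}$ would be a closed smooth $3$-connected manifold with signature $0$. In particular it would be spin.

The class $x\in H^4(V)$ dual to the zero section restricts to $e$, and restriction to the zero section is injective on $H^4$. So $p_1(V)=\pm2x$. With a common sign, $p_1^3[V]=\pm8\cdot24$ and $p_1p_2[V]=\pm2\cdot24$. Eliminating $p_3$ between the $\hat A$-genus and the signature formula gives
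$$\hat A(V)=\frac{(4p_1p_2-3p_1^3)[V]-24\operatorname{sign}V}{2^{10}\cdot3\cdot31}=\pm\frac1{248}.$$
This contradicts the integrality of $\hat A$ for spin manifolds. ∎

## 4. Two curvature estimates

For an orthonormal frame $E_A$, put $\Gamma_{ABC}=\langle\nabla_{E_A}E_B,E_C\rangle$. Then
$$2\Gamma_{ABC}=\langle[E_A,E_B],E_C\rangle-\langle[E_B,E_C],E_A\rangle+\langle[E_C,E_A],E_B\rangle.$$
With the convention that $R_{ABBA}$ is sectional curvature,
$$R_{ABCD}=E_A\Gamma_{BCD}-E_B\Gamma_{ACD}+\sum_N\big(\Gamma_{BCN}\Gamma_{AND}-\Gamma_{ACN}\Gamma_{BND}-(\Gamma_{ABN}-\Gamma_{BAN})\Gamma_{NCD}\big).\tag{4.1}$$

In this section $i,j,k,l$ are horizontal indices and $a,b,c$ are vertical indices. We split a simple bivector as $\xi=\xi_0+\xi_1+\xi_2$ according to the number of vertical factors. Note that $\xi_0$ and $\xi_2$ are simple. We write $\mathcal R(\xi)$ for the curvature quadratic form. The positive constants $c_1$ and $C$ are independent of the small parameter.

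**Lemma 4.1** (cf. [HLY]). *Let $B$ be compact, possibly with boundary, with $\sec>0$. Let $\psi:B\to\mathbb R$ have positive definite Hessian. Let $\theta$ range over a compact smooth family of connections on a principal $K$-bundle over $B$. Put $f=\varepsilon(1-\varepsilon^{3/2}\psi)$. For small $\varepsilon>0$, all the metrics $g_B+f^2|\theta|^2$ have $\sec>0$.*

*Proof.* Let $E_i$ be horizontal lifts of an orthonormal frame of $B$. Let $V_a$ be the fundamental fields of an orthonormal basis of $\operatorname{Im}\mathbb H$, and put $E_a=V_a/f$. Write $[V_a,V_b]=\sum c_{abc}V_c$; the constants $c_{abc}$ are totally skew. Let $\Omega$ be the curvature of $\theta$, and put $\phi_i=E_i\log f$.

The symbols $\Gamma_{ijk}$ are those of $B$. The others are determined by
$$\Gamma_{iaj}=\Gamma_{aij}=\tfrac12f\Omega^a_{ij},\qquad\Gamma_{iab}=0,\qquad\Gamma_{aib}=\phi_i\delta_{ab},\qquad\Gamma_{abc}=\frac{c_{abc}}{2f}.$$
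Equivariance of $\Omega$ gives $V_a\Omega^b_{ij}=\sum_c c_{abc}\Omega^c_{ij}$. Formula (4.1) now yields
$$R_{ijkl}=R^B_{ijkl}+O(\varepsilon^2),\qquad R_{ijka}=O(\varepsilon),\qquad R_{ijab}=O(1),\qquad R_{iabc}=O(\varepsilon),$$
$$R_{iabj}=-\frac{(\operatorname{Hess}f)_{ij}}f\,\delta_{ab}-\frac14\sum_cc_{abc}\Omega^c_{ij}+O(\varepsilon^2).$$
Vertical planes have curvature $f^{-2}-|\phi|^2$.

Let $\xi=(X+U)\wedge(Y+V)$ with $X,Y$ horizontal and $U,V$ vertical, so that $\xi_1=X\wedge V-Y\wedge U$. The middle term of $R_{iabj}$ is skew in $i,j$ and skew in $a,b$. Its contribution to $\mathcal R(\xi)$ is therefore a constant multiple of $\langle\Omega(X,Y),U\times V\rangle$, where the cross product is taken in the frame $E_a$. This is $O(|\xi_0||\xi_2|)$. Hence, for small $\varepsilon$,
$$\mathcal R(\xi)\ge c_1\big(|\xi_0|^2+\varepsilon^{3/2}|\xi_1|^2+\varepsilon^{-2}|\xi_2|^2\big)-C\big(\varepsilon|\xi_0||\xi_1|+|\xi_0||\xi_2|+|\xi_1||\xi_2|\big).$$
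In the variables $|\xi_0|$, $\varepsilon^{3/4}|\xi_1|$, $\varepsilon^{-1}|\xi_2|$, all cross coefficients are $O(\varepsilon^{1/4})$. So the right side is positive. ∎

The next lemma is the reason that the bounds in Theorem B do not depend on $m$. Its conclusion does not involve how fast the fibre metric varies over the base.

**Lemma 4.2.** *Let $E\to S^2$ be a fibre bundle over the unit sphere, with compact fibres that may have boundary. Fix a horizontal distribution. Let $g_\delta\to g$ be fibre metrics and $\psi_\delta\to\psi$ functions on $E$, converging smoothly as $\delta\to0$. Let $w_0>0$, and assume that on every fibre*
$$\sec_g>0,\qquad\operatorname{Hess}_g\psi>0,\qquad|\nabla\psi|_g^2\le1-w_0^2.$$
*Put $w=w_0-\delta\psi_\delta$. Then the metrics $\delta^2g_\delta\oplus w^2g_{S^2}$ have $\sec\ge1-o(1)$ as $\delta\to0$.*

*Proof.* Let $X_i$ be horizontal lifts of an orthonormal frame of $S^2$. Let $V_a$ be a $g_\delta$-orthonormal vertical frame that converges smoothly. Put $E_i=X_i/w$ and $E_a=V_a/\delta$. Since $[X_i,V_a]$ is vertical, the brackets have the following coefficients in this frame:

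- $[E_a,E_b]$ is vertical and $O(\delta^{-1})$.
- $[E_i,E_a]$ is $-(V_a\psi_\delta/w)E_i$ plus a vertical term that is $O(1)$.
- $[E_i,E_j]$ has horizontal part $O(1)$ and vertical part $O(\delta)$.

These bounds persist under differentiation by $X_i$ and $V_a$.

It follows that $\Gamma_{abc}$ is $\delta^{-1}$ times the corresponding symbol of $g_\delta$, and that all other symbols are $O(1)$. Moreover
$$\Gamma_{ibj}=-\frac{V_b\psi_\delta}{w}\,\delta_{ij}+O(\delta),\qquad\Gamma_{ijk}=w_0^{-1}\Gamma^{S^2}_{ijk}+O(\delta).$$

By (4.1), every component $R_{ijCD}$ is $O(1)$, and $R_{iabc}=O(\delta^{-1})$. The only unbounded terms in $R_{iabj}$ are $-E_a\Gamma_{ibj}+\sum_c\Gamma_{abc}\Gamma_{icj}$. Therefore
$$R_{iabj}=\frac{\operatorname{Hess}_{g_\delta}\psi_\delta(V_a,V_b)}{\delta w}\,\delta_{ij}+O(1).$$
In $R_{1221}$ the purely horizontal terms give $w_0^{-2}+O(\delta)$. The remaining terms give $\sum_c\Gamma_{22c}\Gamma_{1c1}+O(\delta)$. Thus
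$$R_{1221}=\frac{1-|\nabla\psi_\delta|^2_{g_\delta}}{w_0^2}+O(\delta)\ge1-o(1).$$
The fibres have bounded second fundamental form. By the Gauss equation, vertical planes have curvature $\delta^{-2}\sec_{g_\delta}+O(1)$. Altogether,
$$\mathcal R(\xi)\ge(1-o(1))|\xi_0|^2+\frac{c_1}\delta|\xi_1|^2+\frac{c_1}{\delta^2}|\xi_2|^2-C|\xi_0|\big(|\xi_1|+|\xi_2|\big)-\frac C\delta|\xi_1||\xi_2|.$$
Now use
$$|\xi_0||\xi_j|\le\delta^{1/2}|\xi_0|^2+\delta^{-1/2}|\xi_j|^2,\qquad \delta^{-1}|\xi_1||\xi_2|\le\delta^{-1/2}|\xi_1|^2+\delta^{-3/2}|\xi_2|^2.$$
This gives $\mathcal R(\xi)\ge(1-o(1))|\xi|^2$. ∎

## 5. Positive curvature on the fibres of $Z$

**Proposition 5.1.** *The bundle $Z\to P$ has a smooth $\tau$-invariant fibre metric with $\sec>0$ that is the unit round metric on $S^8$ for $t$ near $0$ and $1$.*

*Proof.* **Warping functions.** For small $\varepsilon>0$ choose a smooth positively curved metric $dr^2+F(r)^2g_{S^7}$ on $S^8$, with $0\le r\le\ell$, such that:

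- $F=\sin r$ on $[0,\pi/2]$;
- $-\varepsilon\le F'\le0$ wherever $r\ge\pi/2$ and $F\ge\varepsilon$;
- $\ell\le3/\varepsilon$.

To construct $F$, follow $\sin r$ until the slope is $-\varepsilon/2$. Then let the slope decrease strictly, staying above $-\varepsilon$, until $F=\varepsilon$. Finally close up, keeping $F''<0$ and ending in a small round cap.

Fix a smooth function $\beta:[-1,1]\to[0,1]$, independent of $\varepsilon$. We require that it vanish near $\pm1$, equal $1$ on $[-\frac12,\frac12]$, satisfy $\beta'\le0$ on $[0,1]$, and satisfy $\beta'<0$ on $[\cos\frac\pi4,\cos\frac\pi6]$. Put
$$\psi(r)=\int_0^r\beta(F'(s))\,ds,\qquad f=\varepsilon(1-\varepsilon^{3/2}\psi).$$
For small $\varepsilon$ we have $\varepsilon/2\le f\le\varepsilon$ and $|f'|<1$. The function $f$ is constant near both poles.

On the band $B=\{\pi/6\le r\le\pi/4\}$, the metric and $\psi$ do not depend on $\varepsilon$. There $\psi'>0$, $\psi''>0$ and $F'>0$, so $\operatorname{Hess}\psi>0$.

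**The metrics.** Let $D_-=\{r<\ell\}$ and $D_+=\{r>0\}$. Form a principal right $K$-bundle over $S^8$ by gluing $D_-\times K$ to $D_+\times K$ via
$$(r,x,p_-)\mapsto(r,x,p_+),\qquad p_+=\alpha_u(x)^{-1}p_-.$$
The formula $q\star(r,x,p_\pm)=(r,qx,qp_\pm)$ defines a free action of $K$ on the total space. On each piece the quotient map is $(r,x,p_\pm)\mapsto(r,p_\pm^{-1}x)$. Since $p_+^{-1}x=\varphi_u(p_-^{-1}x)$, the quotient is $Z_u$.

Let $\chi(r)$ be a fixed cutoff that rises from $0$ to $1$ in the interior of $B$. The connection
$$\theta_u=(1-\chi)\,p_-^{-1}dp_-+\chi\,p_+^{-1}dp_+$$
is $\star$-invariant. So the metric
$$dr^2+F^2g_{S^7}+f^2|\theta_u|^2\tag{5.1}$$
induces a metric $\gamma_u$ on $Z_u$, depending smoothly on $u$. The principal action of $-1$ induces $\tau$, so $\gamma_u$ is $\tau$-invariant.

**Positivity.** By O'Neill's formula it suffices to show that (5.1) is positively curved on planes orthogonal to the $\star$-orbits. Over $B$ this follows from Lemma 4.1. Near the poles, (5.1) is a product with a round $K$. The planes in question project injectively to $S^8$, so their curvature is positive.

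Elsewhere, (5.1) is the doubly warped product $dr^2+F^2g_{S^7}+f^2g_K$. Put $\lambda=F/f$. A vector orthogonal to the orbit has the form $z\partial_r+X+\Lambda X$. Here $X\in TS^7$, and $\Lambda:TS^7\to TK$ is linear with norm at most $\lambda$ in the metric (5.1).

Such a plane has a basis $X+\Lambda X$, $z\partial_r+Y+\Lambda Y$ with $X\perp Y$. Its unnormalized curvature is
$$z^2\Big(-\frac{F''}F|X|^2-\frac{f''}f|\Lambda X|^2\Big)+\frac{1-F'^2}{F^2}|X|^2|Y|^2+\frac{1-f'^2}{f^2}|\Lambda X\wedge\Lambda Y|^2-\frac{F'f'}{Ff}\big(|X|^2|\Lambda Y|^2+|Y|^2|\Lambda X|^2\big).$$
This is positive provided that
$$-F''>\lambda^3\max(f'',0),\qquad1-F'^2>2\lambda^3\max(F'f',0).\tag{5.2}$$
We have $f'=-\varepsilon^{5/2}\beta(F')$ and $f''=-\varepsilon^{5/2}\beta'(F')F''$. There are three cases.

- If $r\le\pi/2$, then $f''\le0$ and $F'f'\le0$.
- If $r\ge\pi/2$ and $F\ge\varepsilon$, then $f''=0$, $|F'|\le\varepsilon$ and $\lambda\le2/\varepsilon$. So $2\lambda^3F'f'\le16\varepsilon^{1/2}$.
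- If $F\le\varepsilon$, then $\lambda\le2$, $|f''|\le C\varepsilon^{5/2}|F''|$ and $|f'|\le C\varepsilon^{5/2}(1-F'^2)$. Here $C$ depends only on $\beta$.

In each case (5.2) holds for small $\varepsilon$. Fix such an $\varepsilon$. Then every $\gamma_u$ has $\sec>0$.

**Making the ends round.** For $t\notin(\frac13,\frac23)$, the connection is the product connection, and $\gamma_u$ is a fixed metric $\gamma_*$ on $S^8$. We join $\gamma_*$ to the round metric in three stages.

1. Deform $f$ linearly to the constant $\varepsilon$. This increases $f$ and scales down $f'$ and $f''$, so (5.2) is preserved.
2. With $f$ constant, rescale the base to make $\ell=\pi$, and then deform $F$ linearly to $\sin r$. The base stays positively curved, and so does the quotient.
3. Let $f^{-2}$ decrease to $0$. The quotient metrics are Cheeger deformations of the round metric. They depend smoothly on $f^{-2}$ and end at the round metric.

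All these metrics are $\tau$-invariant with $\sec>0$. Parametrize the path smoothly, and constantly near its ends. Insert it over $t\in[0,\frac13]$ and $t\in[\frac23,1]$. ∎

## 6. Proof of Theorem B(2)

### Step 1. A bundle of positively curved discs

Choose a $\tau$-invariant Ehresmann connection on $Z\to P$ that is the product connection near $t=0$ and $t=1$. Parallel transport in the $t$-direction turns the metrics of Proposition 5.1 into paths $g_{t,y}$ of metrics on $S^8$. By compactness they have $\sec\ge\kappa>0$ and uniformly bounded derivatives.

For small constants $c,\nu>0$ put $R=e^{1/\nu}$, and consider
$$ds^2+a(s)^2g_{t,y},\qquad a=c\sqrt s,\qquad t=\nu\log s,\qquad1\le s\le R.\tag{6.1}$$
Let $S=\frac12g_{t,y}^{-1}\partial_tg_{t,y}$. The shape operator of the level sets of $s$ is $L=s^{-1}(\frac12+\nu S)$. For small $\nu$ we have $0<L<1/s$, and the radial curvature operator satisfies
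$$-\partial_sL-L^2=s^{-2}\big(\tfrac14-\nu^2(\partial_tS+S^2)\big)\ge\frac1{5s^2}.$$
Take $c^2<\min(1,\kappa/2)$. By the Gauss equation, planes tangent to the levels have curvature at least $\kappa/a^2-1/s^2\ge\kappa/(2a^2)$. By the Codazzi equation, the components with exactly one radial entry are bounded by $C\nu/(sa)$.

Every plane is spanned by $X$ and $\cos\vartheta\,Y+\sin\vartheta\,\partial_s$, with $X,Y$ orthonormal and tangent to a level. Its curvature is at least
$$\frac{\kappa\cos^2\vartheta}{2a^2}+\frac{\sin^2\vartheta}{5s^2}-\frac{2C\nu|\sin\vartheta\cos\vartheta|}{sa}.$$
This is positive for small $\nu$. Fix $c$ and $\nu$ accordingly.

Extend $a$ to a smooth concave function on $[0,\infty)$ such that:

- $a$ is odd at $0$, with $a'(0)=1$ and $a'''(0)<0$;
- $a''<0$ on $(0,R]$;
- $a(s)=\mu(s+c_0)$ for $s\ge R+1$, with constants $\mu,c_0>0$.

On $S^2\times D^9$ use the fibre metric $ds^2+a^2g_{S^8}$, $0\le s\le1$. Together with (6.1), this gives a fibre metric $g$ with $\sec>0$ on the disc bundle
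$$E=(S^2\times D^9)\cup Z\to S^2.$$
The connection on $Z$, extended as a product over $S^2\times D^9$, gives a horizontal distribution on $E$. It is tangent to the levels of $s$.

Choose a smooth even function $b$ with $b''>0$ for $|s|<R+1$ and $b(s)=|s|$ otherwise. On each fibre of $E$ we have $|\nabla b|\le1$ and
$$\operatorname{Hess}b=b''ds^2+b'\langle L\,\cdot,\cdot\rangle>0.$$
Here $L=a'/a$ for $0<s\le1$, and at the centre the Hessian is $b''(0)g$.

Let $E_m=d_m^*E=(S^2\times D^9)\cup Z_m$, with the pulled-back data. Each fibre of $E_m$ is a fibre of $E$. **The functions $a,b$ and the constants $R,\mu,c_0$ are therefore the same for all $m$.**

### Step 2. The metrics on $\Sigma_m$

Fix $0<T<\pi/2$. For small $\delta>0$ put $\rho=\delta s\in[0,T]$ and
$$\omega=\frac\pi{2(T+\delta c_0)}>1,\qquad A(\rho)=\frac\mu\omega\sin\Big(\frac{\omega\delta\,a(\rho/\delta)}\mu\Big),\qquad w(\rho)=\sin\big(T-\delta\,b(\rho/\delta)\big).$$
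Define
$$G_{m,\delta}=d\rho^2+A^2\hat g+w^2g_{S^2}.$$
For $1\le s\le R$, the tensor $\hat g$ is the fibre metric of $Z_m$, extended by zero on the horizontal spaces of the connection. For other $s$ it is $g_{S^8}$.

At $\rho=0$, the function $A$ is odd with $A'=1$, and $w$ is even and positive. For $\rho\ge\delta(R+1)$ we have
$$A=\frac\mu\omega\cos\big(\omega(T-\rho)\big),\qquad w=\sin(T-\rho).$$
So $S^8$ closes up smoothly at $\rho=0$, and $S^2$ closes up smoothly at $\rho=T$. By (3.1), $G_{m,\delta}$ is a smooth $\tau$-invariant metric on $\Sigma_m$.

### Step 3. Curvature

We claim that, for each fixed $m$, $\sec G_{m,\delta}\ge1-o(1)$ as $\delta\to0$.

On $E_m=\{s\le R\}$ the metric has the form in Lemma 4.2, with $w_0=\sin T$. Indeed, $A/\delta\to a$, so the rescaled fibre metrics converge smoothly to $g$. Also $(\sin T-w)/\delta\to\psi:=b\cos T$ smoothly. The function $\psi$ has positive definite Hessian on the fibres, and $|\nabla\psi|^2\le\cos^2T=1-w_0^2$. The lemma proves the claim on $E_m$.

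On $\{s\ge R\}$ the metric is a doubly warped product of round spheres. Its curvature operator is diagonal, with eigenvalues
$$-\frac{A''}A,\qquad\frac{1-A'^2}{A^2},\qquad-\frac{w''}w,\qquad\frac{1-w'^2}{w^2},\qquad-\frac{A'w'}{Aw}.$$
We bound them in this order. Primes on $a$ and $b$ denote derivatives in $s$.

1. Since $a''\le0$ and $a'\ge\mu$, we have $-A''/A\ge\omega^2a'^2/\mu^2\ge1$ on $(0,T]$.
2. Since $A'\ge0$, it follows that $A'^2+A^2$ is nonincreasing. Its initial value is $1$, so $(1-A'^2)/A^2\ge1$.
3. We have $-w''/w\ge b'^2+\delta^{-1}b''\cot T$. For each $\sigma>0$, the function $b''$ has a positive lower bound on $\{s\geq0: b'\le1-\sigma\}$. Hence $-w''/w\ge1-o(1)$ uniformly.
4. Since $|b'|\le1$, we have $1-w'^2\ge w^2$.
5. For $s\ge R+1$ the last eigenvalue is $\omega\tan(\omega(T-\rho))\cot(T-\rho)\ge1$. For $R\le s\le R+1$, we have $A'/A\ge c_1/\delta$ and $-w'/w\ge b'(R)\cot T>0$. There the eigenvalue tends to infinity.

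This proves the claim.

### Step 4. The limit

Put $\omega_0=\pi/(2T)$. On compact subsets of $\{\rho>0\}$, the metrics converge smoothly to
$$d\rho^2+\frac{\mu^2}{\omega_0^2}\sin^2(\omega_0\rho)\,g_{S^8}+\sin^2(T-\rho)\,g_{S^2}.$$
This metric does not depend on $m$. Let $X_0$ be its completion, which adds a $2$-sphere of radius $\sin T$ at $\rho=0$. For small $\delta$ we have $\operatorname{vol}G_{m,\delta}\ge\frac12\operatorname{vol}X_0$.

Map $\Sigma_m$ onto $X_0$ by projecting $E_m$ to this $2$-sphere and stretching $[\delta R,T]$ linearly onto $[0,T]$. The formulas for $A$ and $w$, together with $a(s)\ge\mu s$, show that this map is $(1+o(1))$-Lipschitz.

Conversely, distances between points of $\{\rho>0\}\subset X_0$ are approximated by lengths of paths in $\{\rho>0\}$, where the metrics converge. Also, for any $\rho_1\in(0,T)$, every point of $\Sigma_m$ lies within $\rho_1$ of $\{\rho\ge\rho_1\}$. So the distortion of the map tends to $0$, and $(\Sigma_m,G_{m,\delta})\to X_0$.

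Forgetting the $S^8$ factor gives a $1$-Lipschitz map from $X_0$ onto a ball of radius $T$ in the unit $3$-sphere. Hence $\operatorname{diam}X_0\ge2T$.

Given $d<\pi$, choose $T<\pi/2$ and $0<\lambda<1$ with $2\lambda T>d$. For each $m$ and all sufficiently small $\delta$, the metric $\lambda^2G_{m,\delta}$ has $\sec\ge1$ and volume at least $v=\frac12\lambda^{11}\operatorname{vol}X_0$. These metrics converge to $X=\lambda X_0$. Only the required smallness of $\delta$ depends on $m$. ∎

## 7. Proof of Corollary C

By Theorem B, the orbifolds $O_m=\Sigma_m/\tau$ carry metrics in $\mathcal O(11,1,\pi,v/2)$, and they are all orbifold homeomorphic. An orbifold diffeomorphism $O_m\to O_{m'}$ lifts to an equivariant diffeomorphism of the universal orbifold covers $\Sigma_m\to\Sigma_{m'}$. This forces $m=m'$.

For $n>11$, let $B$ be the quotient of the round $S^{n-11}$ by a linear involution with exactly two fixed points. The products $O_m\times B$ lie in one class $\mathcal O(n,0,D,v')$ and are all orbifold homeomorphic. The closures of their $11$-dimensional strata are two copies of $O_m$ and, only when $n=19$, one copy of $S^3\times B$.

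A diffeomorphism $O_m\times B\to O_{m'}\times B$ must therefore carry at least one copy of $O_m$ to a copy of $O_{m'}$. Restricting its local lifts gives an orbifold diffeomorphism $O_m\to O_{m'}$, so $m=m'$. This proves part 1.

For part 2, alternate between metrics on $\Sigma_0$ and $\Sigma_1$ that converge to $X$. For part 3, take metrics on $\Sigma_1$ sufficiently close to $X$, and let $d\to\pi$. ∎
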